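\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,fullpage,hyperref}

\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
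\newtheorem{construction}[equation]{Construction}
\newtheorem{nota}[equation]{Notation}
\newtheorem{fact}[equation]{Fact}
\newtheorem{facts}[equation]{Facts}
\newtheorem{exs}[equation]{Examples}
\newtheorem{rem}[equation]{Remark}

\title{Periodic ground states, Haag duality, and N\'eel order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Naaijkens, Penneys, and Wallick [arXiv:2605.10693] derived Haag duality for commuting projector models from the modular conjugation of a boundary algebra.
In this article, we carry this idea to reflection positive Hamiltonians on $\bbZ^d$ which need not be commuting, frustration free, or gapped.
Under an algebraic generation condition, we prove that every periodic ground state is the canonical purification of its restriction to a half-space bounded by a mirror plane, and so satisfies Haag duality for that half-space.
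This applies in every dimension to the Heisenberg antiferromagnet, the XY model, and the transverse field Ising model.
As an application, every periodic ground state of the Heisenberg antiferromagnet is a mixture of pure states of period two.
All of these pure states are N\'eel ordered when $d\geq3$, or when $d=2$ and $S\geq1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A state of a quantum spin system satisfies \emph{Haag duality} for a region if, in its GNS representation, the commutant of the observables in the region is generated by the observables outside it.
This property underlies superselection theory, and it is equivalent to the uniqueness of purifications \cite{vLSW25}.
It is not automatic.
It fails in the presence of a nonabelian anyon \cite{WW26}, and it fails for diagonal half-planes in the cluster state, which is gapped and translation invariant \cite{LvL+26}.
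For spin chains, it is known in the gapped \cite{Mat13} and quasi-free \cite{KMSW06} cases, and for translation invariant pure states it is equivalent to vanishing entropy density \cite{LvL26}.
In higher dimensions, apart from free systems and stacks of chains, the available proofs need either commuting projectors \cite{Naa12,FN15,OPR25,NPW26} or precise hypotheses on the entanglement entropy \cite{KO26,LvL26}.
This leaves the problem open for the basic models of quantum magnetism, which are not solvable and are often gapless.
To our knowledge, Haag duality was not known for a half-space in any ground state of the Heisenberg antiferromagnet on $\bbZ^d$, $d\geq 2$.

In this article, we solve the half-space problem for these models, and for all of their periodic ground states at once.
Our starting point is the idea of \cite{NPW26}: compress by the support of the state, so that the boundary algebra is in standard form, and then recognize the other side of the cut as its image under the modular conjugation.
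In \cite{NPW26}, the required relation between the two sides is an axiom on local ground state projections, which is checked model by model.
Our models have no such projections, and we deduce the relation from energy minimization instead.

The precise hypotheses are given in \S\ref{sec:RP}.
Informally, for each plane $x_1=j+\frac12$ there is an antilinear reflection $\Theta_j$ exchanging the half-spaces $\bbH_j^\pm$ on its two sides, and
\begin{equation}\label{eq:Hsplit}
H=H_j^++\Theta_j(H_j^+)-\sum_c\Theta_j(c)\,c ,
\end{equation}
where $H_j^+$ is supported in $\bbH^+_j$ and the \emph{coupling operators} $c$ are supported in its first layer.
Condition \ref{G:all} asks that the $c$ and their iterated commutators with $H_j^+$ generate all local observables in $\bbH_j^+$.
Condition \ref{G:layer} asks that the $c$ generate the first layer.
Given a state with GNS triple $(\pi,\mathcal H,\Omega)$, we write $\cA_j^\pm\coloneqq\pi(\fA(\bbH_j^\pm))''$.

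\begin{thmalpha}\label{thm:A}
Let $H$ be a reflection positive Hamiltonian on $\bbZ^d$ satisfying \ref{G:all}, let $\omega$ be any periodic ground state, and let $j\in\bbZ$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The state $\omega$ is the canonical purification of its restriction to $\bbH_j^+$.
In particular, $\omega\circ\Theta_j=\overline\omega$, and $\omega(\Theta_j(a)a)\geq0$ for all $a\in\fA(\bbH_j^+)$.
\item Haag duality holds: $(\cA_j^+)'=\cA_j^-$.
\item If \ref{G:layer} also holds, then $\Omega$ is cyclic and separating for $\cA_j^+$, with modular conjugation $\pi(x)\Omega\mapsto\pi(\Theta_j(x))\Omega$.
\end{enumerate}
\end{thmalpha}

Part (3) is a lattice analog of the Reeh--Schlieder theorem and of the Bisognano--Wichmann description of the modular conjugation \cite{BW75}.
We do not assume that $\omega$ is unique, pure, reflection symmetric, or a limit of finite volume ground states.

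Part (1) restricts which ground states can exist.
For the Heisenberg antiferromagnet, N\'eel order has been proved for ground states on tori \cite{DLS78,NP86,KLS88a}, most recently for $S=\frac12$ and $d=2$ \cite{CWN+26}, and for symmetry breaking states built from them \cite{KT94}.
These results do not exclude other periodic ground states without magnetic order.
Statements about all periodic ground states are available for the spin one chain \cite{Tas26}, but we know of none of this kind for $d\geq2$.
With $dk$ the normalized Haar measure on $[-\pi,\pi]^d$, set
\[
I_d\coloneqq\int \max(y,0)\sqrt{\frac{1+y}{1-y}}\;dk,
\qquad\qquad y\coloneqq\frac1d\sum_{i=1}^d\cos k_i .
\]

\begin{thmalpha}\label{thm:B}
Every periodic ground state of the spin $S$ Heisenberg antiferromagnet on $\bbZ^d$ is $2\bbZ^d$-invariant and is a mixture of pure periodic ground states.
Each pure periodic ground state satisfies $\omega(\mathbf S_x)=(-1)^{|x|}\mathbf m$ for some $\mathbf m\in\bbR^3$, and for $d\geq2$,
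\[
|\mathbf m|^2\geq S\big(S-\sqrt{3/2}\,I_d\big).
\]
The right hand side is positive if $d\geq3$, or if $d=2$ and $S\geq1$.
\end{thmalpha}

In finite volume, replacing a state by the canonical purification of one of its halves is the classical reflection argument of \cite{KLS88a,Lie89}; see \cite{LZ25} for its use in frustration-free systems and \cite{Sop25} for canonical purifications of half-planes.
Two obstacles appear in infinite volume.
A limit of canonical purifications need not be a canonical purification.
Moreover, purifying a half-space changes the state at infinity, so a gain in energy does not directly contradict the ground state property.
We overcome these in \S\ref{sec:Variational} by purifying repeatedly about different planes, in the spirit of the chessboard estimates \cite{FILS78}.
We show that any gain would be amplified without bound.
In \S\ref{sec:HD}, the resulting equality in a Cauchy--Schwarz inequality yields the modular relation for the coupling operators, and stationarity propagates it into the bulk.
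Theorem \ref{thm:B} is proved in \S\ref{sec:Neel}.

\section{Background}

In this section, we fix the class of Hamiltonians and recall the modular theory that we need.
The only new statement is Lemma \ref{lem:sqrt}.
For $X\subseteq\bbZ^d$, let $\fA_\loc(X)$ be the algebra of finitely supported elements of $\bigotimes_{x\in X}M_n(\bbC)$, and let $\fA(X)$ be its norm closure.
We omit $X$ when $X=\bbZ^d$, and we write $\tau_x$ for translation by $x$.
Inner products are linear in the second variable, and `ucp' means unital and completely positive.

\subsection{Reflection positive Hamiltonians}\label{sec:RP}

For $j\in\bbZ$, set
\[
L_j\coloneqq\{x: x_1=j\},\qquad \bbH_j^+\coloneqq\{x:x_1>j\},\qquad \bbH_j^-\coloneqq\{x:x_1\leq j\}.
\]
Fix an antilinear $*$-automorphism $\kappa$ of $M_n(\bbC)$ with $\kappa^2=\id$.
Let $\Theta_j$ be the antilinear $*$-automorphism of $\fA$ which applies $\kappa$ at each site and reflects the lattice by $x_1\mapsto 2j+1-x_1$.
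Then $\Theta_j\Theta_i=\tau_{2(j-i)e_1}$.

\begin{defn}\label{defn:RP}
A \emph{reflection positive Hamiltonian} is specified by a finite index subgroup $\Gamma$ of $\{0\}\times\bbZ^{d-1}$ and, for each $j\in\bbZ$,
\begin{itemize}
\item a self-adjoint $h_j\in\fA_\loc(L_j)$, such that $h_{j+1}=\Theta_j(h_j)$, and
\item a finite list $\cC_j$ of self-adjoint elements of $\fA_\loc(L_{j+1})$, such that $\cC_{j+2}=\tau_{2e_1}(\cC_j)$.
\end{itemize}
The Hamiltonian is the formal sum
\[
H\coloneqq\sum_{i\in\bbZ}\sum_{\gamma\in\Gamma}\tau_\gamma(h_i-v_i),
\qquad\qquad
v_i\coloneqq\sum_{c\in\cC_i}\Theta_i(c)\,c .
\]
We write $H_j^+$ for the part of this sum with $i>j$.
The \emph{coupling operators} at $j$ are the $\Gamma$-translates of the elements of $\cC_j$.
\end{defn}

The definition gives
\begin{equation}\label{eq:symmetry}
\Theta_j(h_i)=h_{2j+1-i},\qquad\qquad\Theta_j(v_i)=v_{2j-i},
\end{equation}
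and hence \eqref{eq:Hsplit}.
Formal sums only enter through their commutators with local operators, which are finite sums.

\begin{rem}\label{rem:shrink}
We may replace $\Gamma$ by any finite index subgroup, summing $h_j$ and concatenating $\cC_j$ over coset representatives.
This changes neither $H$ nor the set of coupling operators.
We may also arrange that any given coupling operator at $j$ belongs to $\cC_j$.
\end{rem}

\begin{defn}
The \emph{boundary algebra} $\fB_j$ is the smallest unital subalgebra of $\fA_\loc(\bbH_j^+)$ which contains the coupling operators at $j$ and is invariant under $[H_j^+,\,\cdot\,]$.
We consider two conditions, each required for all $j$.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G:all} $\fB_j=\fA_\loc(\bbH_j^+)$.
\item\label{G:layer} The coupling operators at $j$ generate $\fA_\loc(L_{j+1})$.
\end{enumerate}
\end{defn}

Some condition like \ref{G:all} is needed for Theorem \ref{thm:A}, since every state is a ground state of $H=0$.

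\begin{exs}\label{exs:models}
The following models are reflection positive and satisfy \ref{G:all} in each of the $d$ coordinate directions.
Here $|x|\coloneqq x_1+\dots+x_d$, and $\langle xy\rangle$ runs over nearest neighbor pairs.
\begin{itemize}
\item
For any spin $S$, any $\mathbf B\in\bbR^3$, and $J_1,J_2,J_3\geq0$ with at least two positive, let
\[
H=\sum_{\langle xy\rangle}\sum_{a=1}^3J_aS^a_xS^a_y-\sum_x(-1)^{|x|}\,\mathbf B\cdot\mathbf S_x .
\]
This includes the Heisenberg antiferromagnet and, after a sublattice rotation, the ferromagnetic XY model.
We take $\kappa(S^a)=-S^a$ and coupling operators $\sqrt{J_a}\,S_x^a$.
Two spin components generate $M_{2S+1}(\bbC)$, so \ref{G:layer} holds.
Suppose $\fB_j$ contains the local operators of $L_{j+1},\dots,L_i$, and let $x\in L_i$.
Subtracting from $[H_j^+,S_x^b]$ its terms supported in these layers, we get
$\sum_{a\neq b}J_a[S_x^a,S_x^b]S^a_{x+e_1}\in\fB_j$.
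The two commutators are linearly independent and $\fB_j$ contains the matrix units at $x$, so $J_aS^a_{x+e_1}\in\fB_j$ for $a\neq b$.
Varying $b$ and inducting on $i$ proves \ref{G:all}.
\item
For the transverse field Ising model $H=-\sum_{\langle xy\rangle}Z_xZ_y-\lambda\sum_xX_x$ with $\lambda\neq0$, we take $\kappa$ to be complex conjugation and coupling operators $Z_x$.
If $Z_x\in\fB_j$, then $\fB_j$ contains $[H^+_j,Z_x]$, which is a nonzero multiple of $Y_x$.
The same induction proves \ref{G:all}.
\end{itemize}
\end{exs}

A state is \emph{periodic} if it is invariant under a finite index subgroup of $\bbZ^d$.
It is a \emph{ground state} if $\omega(x^*[H,x])\geq0$ for all $x\in\fA_\loc$.

\begin{fact}[{\cite{BKR78}, \cite[\S6.2.7]{BR2}}]\label{fact:GS}
A periodic state is a ground state if and only if it minimizes the energy density among periodic states.
Every ground state satisfies $\omega([H,x])=0$ for all $x\in\fA_\loc$.
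\end{fact}

\subsection{Self-polar forms}

Let $\varphi$ be a state on a unital $\mathrm C^*$-algebra $A$.
We put $M\coloneqq\pi_\varphi(A)''$ in standard form on a Hilbert space $K$, with conjugation $J$, and we suppress $\pi_\varphi$.
Let $\xi$ be the vector in the natural cone which represents $\varphi$, and let $p\in M$ be the support of $\varphi$.

\begin{facts}[{\cite{Haa75}}]\label{facts:std}
We use the following properties of standard forms.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S:commutant}
$JMJ=M'$, $J\xi=\xi$, and $JzJ=z^*$ for all $z\in Z(M)$.
\item\label{S:support}
$pK=\overline{M'\xi}$ and $JpJK=\overline{M\xi}$.
Since $M$ acts faithfully on $\overline{M\xi}$, the projection $p$ has central support one, and so $\xi$ is cyclic for $M\vee M'$.
\item\label{S:corner}
On $pJpJK$, the vector $\xi$ is cyclic and separating for $pMp$, and its modular conjugation is the restriction of $J$.
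We write $\Delta$ for its modular operator.
\item\label{S:auto}
Every automorphism of $A$ preserving $\varphi$ is implemented by a unitary which commutes with $J$ and fixes $\xi$.
\end{enumerate}
\end{facts}

The \emph{self-polar form} of $\varphi$ \cite{Wor74} is
\[
s_\varphi(b,a)\coloneqq\langle\xi,JbJa\xi\rangle=\langle\Delta^{1/4}pbp\xi,\Delta^{1/4}pap\xi\rangle,
\qquad\qquad a,b\in M.
\]
It is a positive sesquilinear form.
We abbreviate $s_\varphi(a)\coloneqq s_\varphi(a,a)$, which vanishes exactly when $pap=0$.
We extend the definition to positive functionals by $s_{t\varphi}=ts_\varphi$.
The next lemma is known \cite{PW75,Kos86}; we prove it because we do not assume faithfulness.

\begin{lem}\label{lem:formula}
For $a\in A$ and $\lambda>0$, set $f_\varphi(a,\lambda)\coloneqq\inf\{\lambda\varphi(y^*y)+\varphi(zz^*):y,z\in A,\ y+z=a\}$.
The infimum is unchanged if $y,z$ range over $M$, and
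\begin{equation}\label{eq:formula}
s_\varphi(a)=\frac1\pi\int_0^\infty f_\varphi(a,\lambda)\,\lambda^{-3/2}\,d\lambda .
\end{equation}
With the infimum over $M$, this holds for all $a\in M$.
Consequently,
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{mono:order} if $\varphi'\geq\varphi$, then $s_{\varphi'}(a)\geq s_\varphi(a)$ for $a\in A$, and
\item\label{mono:cp} if $\Lambda$ is a ucp map from $A$ to $A$ or to $pMp$, then $s_\varphi(\Lambda(a))\leq s_{\varphi\circ\Lambda}(a)$ for $a\in A$.
\end{enumerate}
\end{lem}
\begin{proof}
The quantity being minimized is $\lambda\|y\xi\|^2+\|z^*\xi\|^2$, so the first claim follows from Kaplansky's density theorem.
Compressing $y$ and $z$ by $p$ does not increase this quantity.
Conversely, a decomposition of $pap$ gives a decomposition of $a$ with the same value, by adding $ap^\perp$ to $y$ and $p^\perp ap$ to $z$.
We may thus assume that $a,y,z\in pMp$, where $\|z^*\xi\|=\|\Delta^{1/2}z\xi\|$.
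As $pMp\xi$ is a core for $\Delta^{1/2}$, the spectral theorem gives
$f_\varphi(a,\lambda)=\langle a\xi,\lambda\Delta(\lambda+\Delta)^{-1}a\xi\rangle$.
Now \eqref{eq:formula} follows from $t^{1/2}=\frac1\pi\int_0^\infty\lambda t(\lambda+t)^{-1}\lambda^{-3/2}d\lambda$.
Part \ref{mono:order} is immediate.
For \ref{mono:cp}, apply $\Lambda$ to a decomposition of $a$ and use the Kadison--Schwarz inequality.
\end{proof}

The following estimate will force the support projection to commute with the coupling operators.

\begin{lem}\label{lem:sqrt}
Suppose $c=c^*\in A$ does not commute with $p$, and set $\varphi_c\coloneqq\varphi(c\,\cdot\,c)$.
There is an $\eta>0$ such that $s_{\varphi+t\varphi_c}(c)\geq s_\varphi(c)+\eta\sqrt t$ for all sufficiently small $t>0$.
\end{lem}
\begin{proof}
By \ref{S:support}, $p^\perp c\xi\neq0$.
Write $f\coloneqq f_\varphi(c,\cdot)$ and $f_t\coloneqq f_{\varphi+t\varphi_c}(c,\cdot)$, so that $f_t\geq f$.
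By \eqref{eq:formula}, it suffices to find $\beta>0$ such that $f_t\geq f+\beta t$ on $[t,2t]$ for all small $t$.
If there is no such $\beta$, then there are $t_n\to0$, $\lambda_n\in[t_n,2t_n]$, and decompositions $c=y_n+z_n$ with
\begin{equation}\label{eq:almostmin}
\lambda_n\|y_n\xi\|^2+\|z_n^*\xi\|^2+t_n\|z_n^*c\xi\|^2\leq f(\lambda_n)+t_n/n .
\end{equation}
The decomposition $c=py_n+(z_n+p^\perp y_n)$ shows that $f(\lambda_n)\leq\lambda_n\|py_n\xi\|^2+\|z_n^*\xi\|^2$.
Hence \eqref{eq:almostmin} gives
\[
p^\perp y_n\xi\to0\qquad\text{and}\qquad z_n^*c\xi\to0 .
\]
Since also $f(\lambda_n)\leq\lambda_n\|c\xi\|^2$, it further gives that $y_n\xi$ is bounded and $z_n^*\xi\to0$.
Thus $z_n\xi$ is bounded, and for $m'\in M'$ we have $\langle m'\xi,z_n\xi\rangle=\langle m'z_n^*\xi,\xi\rangle\to0$.
So $pz_n\xi\to0$ weakly, while $p^\perp z_n\xi\to p^\perp c\xi$ in norm.
Therefore $\langle c\xi,z_n\xi\rangle\to\|p^\perp c\xi\|^2>0$.
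But $\langle c\xi,z_n\xi\rangle=\langle z_n^*c\xi,\xi\rangle\to0$, a contradiction.
\end{proof}

\subsection{Canonical purifications}

We now take $A=\fA(\bbH_j^+)$.

\begin{construction}[{\cite{Wor72}}]\label{constr:purif}
For a state $\varphi$ on $\fA(\bbH_j^+)$, the assignment $\Theta_j(b)a\mapsto JbJa$ defines a representation of $\fA_\loc$, and hence of $\fA$, on $K$.
The vector state of $\xi$ is the \emph{canonical purification} $\widehat\varphi$:
\[
\widehat\varphi(\Theta_j(b)a)=s_\varphi(b,a)\qquad\qquad\forall\,a,b\in\fA(\bbH_j^+).
\]
By \ref{S:support}, this is the GNS representation of $\widehat\varphi$.
In it, the two half-spaces generate $M$ and $JMJ=M'$, and $J$ implements $\Theta_j$.
Thus $\widehat\varphi\circ\Theta_j=\overline{\widehat\varphi}$.
If $\varphi$ is $\Gamma$-invariant, then so is $\widehat\varphi$ by \ref{S:auto}.
\end{construction}

\begin{nota}
A state $\sigma$ on $\fA$ gives two states on $\fA(\bbH_j^+)$, namely
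\[
\sigma_j^+(a)\coloneqq\sigma(a)\qquad\text{and}\qquad\sigma_j^-(a)\coloneqq\overline{\sigma(\Theta_j(a))}.
\]
For a state $\varphi$ on $\fA(\bbH_j^+)$, we set $r_j(\varphi)\coloneqq\sum_{c\in\cC_j}s_\varphi(c)=\widehat\varphi(v_j)$.
\end{nota}

The next lemma is a form of Woronowicz's maximum principle \cite{Wor74}.

\begin{lem}\label{lem:CS}
Let $\sigma$ be a state on $\fA$, and let $M,p$ be associated to $\varphi\coloneqq\sigma_j^+$.
There is a ucp map $\Psi\colon\fA(\bbH_j^+)\to pMp$ such that
\[
\sigma(\Theta_j(b)a)=s_\varphi(\Psi(b),a),\qquad\varphi\circ\Psi=\sigma_j^-,\qquad s_\varphi(\Psi(b))\leq s_{\sigma_j^-}(b).
\]
In particular,
\begin{equation}\label{eq:CS}
\sigma(v_j)^2\leq r_j(\sigma_j^-)\,r_j(\sigma_j^+).
\end{equation}
\end{lem}
\begin{proof}
Let $W$ be the isometry $a\xi\mapsto\pi_\sigma(a)\Omega_\sigma$ from $JpJK$ into the GNS space of $\sigma$.
The operator $W^*\pi_\sigma(\Theta_j(b))W$ commutes with the action of $M$ on $JpJK$, so it lies in $J(pMp)J$.
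Define $\Psi(b)\coloneqq JW^*\pi_\sigma(\Theta_j(b))WJ$.
This map is linear and ucp, and it satisfies the first identity.
Taking $a=1$ gives the second, and the inequality is Lemma \ref{lem:formula}\ref{mono:cp}.
Finally, \eqref{eq:CS} is the Cauchy--Schwarz inequality applied to $\sigma(v_j)=\sum_{c\in\cC_j}s_\varphi(\Psi(c),c)$.
\end{proof}

\section{A variational principle for half-spaces}\label{sec:Variational}

Throughout this section, $H$ is reflection positive and $\omega$ is a periodic ground state.
Neither \ref{G:all} nor \ref{G:layer} is needed here.
By Remark \ref{rem:shrink}, we may assume that $\omega$ is $\Gamma$-invariant.
Let $P$ be an even period of $\omega$ in the direction $e_1$, and let
\[
e\coloneqq\frac1P\sum_{i=1}^P\omega(h_i-v_i).
\]

\begin{defn}
Let $\cS_j$ be the set of $\Gamma$-invariant states on $\fA(\bbH_j^+)$ which agree with $\omega$ on $\fA(\bbH_k^+)$ for some $k\geq j$.
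For $\psi\in\cS_j$, define
\[
U_j(\psi)\coloneqq\sum_{i=j+1}^m\big(\psi(h_i-v_i)-e\big),
\qquad\qquad
F_j(\psi)\coloneqq2U_j(\psi)-r_j(\psi),
\]
where $m$ is any sufficiently large multiple of $P$.
The choice of $m$ is irrelevant by the definition of $e$.
\end{defn}

One should think of $F_j(\psi)$ as the surface energy of $\widehat\psi$ per $\Gamma$-cell.

\begin{lem}\label{lem:bounded}
$F_*\coloneqq\inf\{F_j(\psi):j\in\bbZ,\ \psi\in\cS_j\}$ is finite.
\end{lem}
\begin{proof}
Given $\psi\in\cS_j$ and a large $m$ as above, choose $m'\in\{m-1,m\}$ so that $\ell\coloneqq m'-j$ is even.
Restrict $\psi$ to the slab $L_{j+1}\cup\dots\cup L_{m'}$, and let $\chi$ be the product of the translates of this restriction by multiples of $\ell e_1$.
Then $\chi$ is periodic, so $\sum_{i=j+1}^{m'}(\chi(h_i-v_i)-e)\geq0$ by Fact \ref{fact:GS}.
In this sum, $\chi$ agrees with $\psi$ on every term except $v_{m'}$.
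Hence $U_j(\psi)$ is bounded below by a constant depending only on $e$ and $\max_i(\|h_i\|+\|v_i\|)$.
Also $r_j(\psi)\leq\sum_{c\in\cC_j}\|c\|^2$, which is bounded in $j$.
\end{proof}

\subsection{Repeated purification}

\begin{thm}\label{thm:var}
For every $k\in\bbZ$, the state $\omega_k^+$ minimizes $F_k$ on $\cS_k$, and
\[
r_k(\omega_k^+)=\omega(v_k)=r_k(\omega_k^-).
\]
\end{thm}
\begin{proof}
The numbers $b_k\coloneqq\omega(v_k)$, $\rho_k\coloneqq r_k(\omega_k^+)$, $u_k\coloneqq U_k(\omega_k^+)$, and $F_k(\omega_k^+)=2u_k-\rho_k$ only depend on $k$ modulo $P$.
Fix a residue class, and take any $j\in\bbZ$ and $\psi\in\cS_j$.
Choose $k>j$ in the residue class so large that $\psi$ agrees with $\omega$ on $\fA(\bbH_{k-1}^+)$.
Let $\sigma\coloneqq\widehat\psi$ be the canonical purification about the plane $j$.
We cut $\sigma$ at the mirror image of the plane $k$, by setting
\[
j'\coloneqq2j-k\qquad\text{and}\qquad\psi'\coloneqq\sigma_{j'}^+\in\cS_{j'}.
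\]

We first compute $U_{j'}(\psi')$.
By \eqref{eq:symmetry} and the $\Theta_j$-symmetry of $\sigma$,
\[
\sum_{i=j'+1}^j\sigma(h_i)=\sum_{i=j+1}^k\psi(h_i),
\qquad\qquad
\sum_{i=j'+1}^j\sigma(v_i)=\sum_{i=j+1}^k\psi(v_i)-b_k+r_j(\psi),
\]
where we used $\psi(v_k)=b_k$ and $\sigma(v_j)=r_j(\psi)$.
Since $\sum_{i=j+1}^k(\psi(h_i-v_i)-e)=U_j(\psi)-u_k$, we obtain
\begin{equation}\label{eq:U'}
U_{j'}(\psi')=\big(U_j(\psi)-u_k+b_k-r_j(\psi)\big)+U_j(\psi)=F_j(\psi)-u_k+b_k .
\end{equation}

Next we bound $r_{j'}(\psi')$ from below.
We have $\sigma(v_{j'})=\psi(v_k)=b_k$.
Moreover, $\Theta_j\Theta_{j'}=\tau_{(k-j')e_1}$ carries $\fA(\bbH^+_{j'})$ to $\fA(\bbH_k^+)$ and $\cC_{j'}$ to $\cC_k$, and
$\sigma_{j'}^-=\omega_k^+\circ\Theta_j\Theta_{j'}$.
Thus $r_{j'}(\sigma_{j'}^-)=\rho_k$, and \eqref{eq:CS} gives $b_k^2\leq\rho_k\,r_{j'}(\psi')$.
Equivalently,
\begin{equation}\label{eq:r'}
r_{j'}(\psi')\geq2b_k-\rho_k+\delta_k,
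\qquad\qquad
\delta_k\coloneqq\frac{(\rho_k-b_k)^2}{\rho_k}.
\end{equation}
If $\rho_k=0$, then $b_k=0$, and \eqref{eq:r'} holds with $\delta_k\coloneqq0$.

Combining \eqref{eq:U'} and \eqref{eq:r'}, we get
\[
F_*\leq F_{j'}(\psi')\leq2F_j(\psi)-F_k(\omega_k^+)-\delta_k .
\]
The last two terms only depend on the fixed residue class.
We may therefore take the infimum over $j$ and $\psi$, and cancel $F_*$ using Lemma \ref{lem:bounded}.
This yields
\[
F_k(\omega_k^+)+\delta_k\leq F_*\leq F_k(\omega_k^+).
\]
Hence $F_k(\omega_k^+)=F_*$ and $\rho_k=b_k$.

Finally, $\overline{\omega\circ\Theta_k}$ is again a periodic ground state.
It restricts to $\omega_k^-$ on $\fA(\bbH_k^+)$ and takes the value $b_k$ on $v_k$.
Applying what we have proved to this state gives $r_k(\omega_k^-)=b_k$.
\end{proof}

\subsection{Two consequences of minimality}

Fix $j$, set $\varphi\coloneqq\omega_j^+$, and let $M,p$ be associated to $\varphi$.
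Theorem \ref{thm:var} remains valid after shrinking $\Gamma$, which lets us test minimality against local perturbations repeated along the plane.

\begin{cor}\label{cor:stationary}
$\widehat\varphi([H,x])=0$ for all $x\in\fA_\loc$.
\end{cor}
\begin{proof}
We may assume $x=x^*$.
Shrink $\Gamma$ so that the $\Gamma$-translates of the support of $x$ are disjoint, and set
$\sigma_t\coloneqq\widehat\varphi\circ\prod_{\gamma\in\Gamma}\Ad\tau_\gamma(e^{itx})$.
Both $\psi_t^\pm\coloneqq(\sigma_t)_j^\pm$ lie in $\cS_j$.
By \eqref{eq:CS} and Theorem \ref{thm:var},
\[
\cE(t)\coloneqq U_j(\psi_t^+)+U_j(\psi_t^-)-\sigma_t(v_j)
\geq\tfrac12\big(F_j(\psi_t^+)+F_j(\psi_t^-)\big)\geq F_j(\varphi)=\cE(0).
\]
By \eqref{eq:symmetry}, $\cE(t)-\cE(0)=\sum_{l\in\bbZ}(\sigma_t-\widehat\varphi)(h_l-v_l)$, where only a fixed finite set of $l$ contributes.
Differentiating and using the $\Gamma$-invariance of $\widehat\varphi$, we find $0=\cE'(0)=i\,\widehat\varphi([x,H])$.
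\end{proof}

The finite volume analog of the next statement appears in \cite[\S3]{LZ25}.

\begin{cor}\label{cor:support}
The support projection $p$ commutes with every coupling operator at $j$.
\end{cor}
\begin{proof}
Suppose $c$ is a coupling operator which does not commute with $p$.
By Remark \ref{rem:shrink}, we may assume that $c\in\cC_j$ and that the $\Gamma$-translates of the support of $c$ are disjoint.
Set $w\coloneqq(1-\|c\|^{-2}c^2)^{1/2}$, and for $0\leq t\leq1$ define ucp maps on $\fA(\bbH^+_j)$ by
\[
\Lambda_t(x)\coloneqq(1-t)x+t\big(\|c\|^{-2}cxc+wxw\big),
\qquad\qquad
\Phi_t\coloneqq\prod_{\gamma\in\Gamma}\tau_\gamma\circ\Lambda_t\circ\tau_{-\gamma}.
\]
The factors act on disjoint finite subsets of $L_{j+1}$.
Hence $\varphi_t\coloneqq\varphi\circ\Phi_t$ lies in $\cS_j$, and $U_j(\varphi_t)=U_j(\varphi)+O(t)$.

Given $c'\in\cC_j$, let $\Phi_t'$ be the product of the finitely many factors, say $N$, which meet the support of $c'$.
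The product of the remaining factors fixes $c'$.
Since $\varphi\circ\Phi_t'\geq(1-t)^N\varphi$, Lemma \ref{lem:formula} gives
\[
s_{\varphi_t}(c')\geq s_{\varphi\circ\Phi_t'}(c')\geq(1-t)^Ns_\varphi(c').
\]
When $c'=c$, we have $\Phi'_t=\Lambda_t$ and $\varphi\circ\Lambda_t\geq(1-t)(\varphi+t\|c\|^{-2}\varphi_c)$.
So by Lemma \ref{lem:sqrt}, $s_{\varphi_t}(c)\geq s_\varphi(c)+\eta'\sqrt t-O(t)$ for some $\eta'>0$.
Altogether,
\[
F_j(\varphi_t)\leq F_j(\varphi)-\eta'\sqrt t+O(t),
\]
which contradicts Theorem \ref{thm:var} for small $t$.
\end{proof}

\section{Haag duality for half-spaces}\label{sec:HD}

We keep the notation $\omega,j,\varphi,M,p$ from the previous section.
Let $\Psi$ be the map which Lemma \ref{lem:CS} associates to $\omega$.

\subsection{The modular relation on the boundary algebra}

The first two steps below follow the pattern of Petz's analysis of equality in monotonicity inequalities \cite{Pet88}.

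\begin{prop}\label{prop:relation}
For every $b\in\fB_j$, we have $\Psi(b)=pbp$.
Equivalently,
\[
\omega(\Theta_j(b)a)=\widehat\varphi(\Theta_j(b)a)\qquad\qquad\forall\,a\in\fA(\bbH_j^+).
\]
\end{prop}
\begin{proof}
Set $D\coloneqq\omega-\widehat\varphi$, so that $D(\Theta_j(b)a)=s_\varphi(\Psi(b)-b,a)$.
Since $\fA_\loc(\bbH_j^+)$ is strongly dense in $M$ and $s_\varphi$ is nondegenerate on $pMp$,
\[
\cG\coloneqq\{b\in\fA_\loc(\bbH_j^+):\Psi(b)=pbp\}
=\{b\in\fA_\loc(\bbH_j^+):D(\Theta_j(b)a)=0\ \ \forall a\in\fA_\loc(\bbH_j^+)\}.
\]
This is a subspace containing $1$.
We show that $\fB_j\subseteq\cG$ in three steps.

\smallskip\noindent\underline{Step 1:}
Every coupling operator $c$ satisfies $\Psi(c)=pc=cp$.
By Lemma \ref{lem:CS} and Theorem \ref{thm:var},
\[
\sum_{c\in\cC_j}s_\varphi(\Psi(c)-c)\leq r_j(\omega_j^-)-2\omega(v_j)+r_j(\omega_j^+)=0.
\]
Thus $\Psi(c)=pcp$ for $c\in\cC_j$, and so for all coupling operators by Remark \ref{rem:shrink}.
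Now apply Corollary \ref{cor:support}.

\smallskip\noindent\underline{Step 2:}
Every coupling operator $c$ satisfies $c\,\cG\subseteq\cG$ and $\cG c\subseteq\cG$.
By Step 1 and the Kadison--Schwarz inequality,
\[
\omega_j^+(c^2)=\varphi(\Psi(c)^2)\leq\varphi(\Psi(c^2))=\omega_j^-(c^2).
\]
The periodic ground state $\overline{\omega\circ\Theta_j}$ has $\omega_j^+$ and $\omega_j^-$ interchanged, so the reverse inequality holds as well.
Since $\varphi$ is faithful on $pMp$, we get $\Psi(c^2)=\Psi(c)^2$.
Hence $c$ lies in the multiplicative domain of $\Psi$ \cite{Cho74}.
That is, $\Psi(cb)=c\Psi(b)$ and $\Psi(bc)=\Psi(b)c$ for all $b$, which proves the claim because $c$ commutes with $p$.

\smallskip\noindent\underline{Step 3:}
We have $[H_j^+,\cG]\subseteq\cG$.
For $b\in\cG$ and $a\in\fA_\loc(\bbH_j^+)$, \eqref{eq:Hsplit} gives
\[
[H,\Theta_j(b)a]=\Theta_j([H_j^+,b])\,a+\Theta_j(b)\,[H_j^+,a]-\sum_c\big(\Theta_j(cb)\,ca-\Theta_j(bc)\,ac\big),
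\]
where only finitely many coupling operators contribute.
By Fact \ref{fact:GS} and Corollary \ref{cor:stationary}, $D$ vanishes on the left hand side.
By Step 2, it vanishes on every term on the right except possibly the first.
So it vanishes on the first term too, and $[H_j^+,b]\in\cG$.

\smallskip
To conclude, consider the unital algebra of all $x\in\fA_\loc(\bbH_j^+)$ with $x\cG\subseteq\cG$.
It contains the coupling operators by Step 2.
It is invariant under $[H_j^+,\,\cdot\,]$ by Step 3 and the identity $[H_j^+,x]b=[H_j^+,xb]-x[H_j^+,b]$.
It therefore contains $\fB_j$, and $\fB_j=\fB_j\cdot1\subseteq\cG$.
\end{proof}

\begin{rem}
In the notation of Lemma \ref{lem:CS}, the proposition says that $W^*\pi(\Theta_j(b))\Omega=\Delta^{1/2}pb^*p\,\xi$ for $b\in\fB_j$.
This is the analog of the axiom (LTO-RP) of \cite{NPW26}, with the support projection $p$ taking the place of the local ground state projections.
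\end{rem}

\subsection{The proof of Theorem \ref{thm:A}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \ref{G:all} and Proposition \ref{prop:relation}, $\omega$ and $\widehat\varphi$ agree on $\fA_\loc$, which proves (1).
By Construction \ref{constr:purif}, we may identify the GNS representation of $\omega$ with the standard form of $M$, in such a way that
\[
\Omega=\xi,\qquad\cA_j^+=M,\qquad\cA_j^-=JMJ=M',\qquad J\pi(x)\Omega=\pi(\Theta_j(x))\Omega.
\]
This proves (2).

For (3), let $p_j\in\cA_j^+$ be the support of $\omega$.
By (2) and \ref{S:support}, $p_j$ is the projection onto $\overline{\cA_j^-\Omega}$.
By Corollary \ref{cor:support} and \ref{G:layer}, this subspace is invariant under $\pi(\fA(L_{j+1}))$, and hence under $\cA_{j+1}^-$.
Thus $p_{j+1}=p_j$ for all $j$.
Since $\bigcup_k\cA_k^-\Omega$ is dense, $p_j=1$.
The claim now follows from \ref{S:corner}.
\end{proof}

\begin{cor}\label{cor:pure}
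Suppose $H$ is reflection positive and satisfies \ref{G:all} in each of the $d$ coordinate directions.
Then every periodic ground state is $2\bbZ^d$-invariant, and it is a mixture of pure periodic ground states.
\end{cor}
\begin{proof}
Let $\omega$ be a periodic ground state, and let $J_j$ be the antiunitary $\pi(x)\Omega\mapsto\pi(\Theta_j(x))\Omega$.
By Theorem \ref{thm:A}(1), $\omega$ is invariant under $\Theta_1\Theta_0=\tau_{2e_1}$, which is implemented by $J_1J_0$.
By Haag duality, for every $j$,
\[
\pi(\fA)'=(\cA_j^+)'\cap(\cA_j^-)'=Z(\cA_j^+).
\]
So $J_jzJ_j=z^*$ for all $z\in\pi(\fA)'$ by \ref{S:commutant}, and $J_1J_0$ commutes with $\pi(\fA)'$.
The same holds in the other directions.
Thus $\omega$ is $2\bbZ^d$-invariant, and $\pi(\fA)'$ commutes with the unitaries implementing $2\bbZ^d$.

If $\omega$ is extremal among $2\bbZ^d$-invariant states, then only scalars commute with both $\pi(\fA)$ and these unitaries \cite[Thm.~4.3.17]{BR1}.
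Hence $\pi(\fA)'=\bbC$ and $\omega$ is pure.
By Fact \ref{fact:GS}, the periodic ground states form a closed face of the metrizable compact convex set of $2\bbZ^d$-invariant states.
The result follows from Choquet's theorem.
\end{proof}

\section{N\'eel order in every periodic ground state}\label{sec:Neel}

In this section, $H=\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y$ and $\mathbf T_x\coloneqq(-1)^{|x|}\mathbf S_x$.
The first sentence of Theorem \ref{thm:B} follows from Examples \ref{exs:models} and Corollary \ref{cor:pure}.
Let $\omega$ be a pure periodic ground state.
We suppress $\pi$, and we write $H_\omega\geq0$ for the GNS Hamiltonian.
By Theorem \ref{thm:A}(1), applied in every direction, $\omega(\mathbf S_x)=-\omega(\mathbf S_y)$ for neighboring $x,y$.
Thus $\mathbf m\coloneqq\omega(\mathbf T_x)$ is independent of $x$.

To bound $|\mathbf m|$, we show that the infrared bound of \cite{DLS78,NP86,KLS88a} holds in $\omega$.
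Purity is what allows us to transfer it from the torus.

\subsection{Gaussian domination in a pure state}

For a real function $f$ on the sites, set
\[
O_f\coloneqq\sum_{\langle xy\rangle}(f_x-f_y)(T_x^3-T_y^3),
\qquad\qquad
Q_f\coloneqq\frac12\sum_{\langle xy\rangle}(f_x-f_y)^2 .
\]

\begin{fact}[{\cite{DLS78,KLS88a}}]\label{fact:GD}
On a discrete torus of even side length, for every real $f$, the lowest eigenvalue of $H-O_f+Q_f$ is at least that of $H$.
\end{fact}

\begin{lem}\label{lem:IR}
For every finitely supported $f\colon\bbZ^d\to\bbR$, we have $\omega(O_f)=0$ and
\[
\omega(O_f^2)^2\leq\tfrac12\,Q_f\;\omega([O_f,[H,O_f]]).
\]
\end{lem}
\begin{proof}
The first claim holds because $\omega(T^3_x)$ is constant.
Let $u$ be a local unitary, let $L$ be large and even, and let $f^L$ be the sum of the $L\bbZ^d$-translates of $f$.
The restriction of a periodic state to a large box is a trial state on the corresponding torus.
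So by Fact \ref{fact:GD}, no periodic state has an energy density for $H-O_{f^L}+Q_{f^L}$ below the ground state energy density of $H$.
We apply this to $\omega\circ\prod_{z\in L\bbZ^d}\Ad\tau_z(u^*)$.
For large $L$, no term of the Hamiltonian meets two of the translated perturbations, and the inequality reads
\[
\omega(u^*[H,u])-\omega(u^*O_fu)+Q_f\geq0 .
\]
Now take $u=e^{ita}$ for a self-adjoint local $a$, replace $f$ by $tf$, and expand to order $t^2$.
Setting $\zeta\coloneqq O_f\Omega$, we obtain
\begin{equation}\label{eq:quadratic}
\langle a\Omega,H_\omega a\Omega\rangle-2\operatorname{Re}\langle ia\Omega,\zeta\rangle+Q_f\geq0 .
\end{equation}
Local operators form a core for the generator of the dynamics $\alpha_t$ \cite[Thm.~6.2.4]{BR2}, so \eqref{eq:quadratic} holds for all self-adjoint $a$ in its domain.

Since $\omega$ is pure and $\zeta\perp\Omega$, Kadison's transitivity theorem provides a self-adjoint $a_0\in\fA$ with $ia_0\Omega=\zeta$.
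Averaging $\alpha_t(a_0)$ against Gaussians gives self-adjoint elements $a_s$ in the domain of the generator, with $ia_s\Omega=e^{-sH_\omega^2}\zeta$.
Put $a=\lambda a_s$ in \eqref{eq:quadratic} and let $s\downarrow0$.
As $\zeta$ is in the domain of $H_\omega$,
\[
\lambda^2\langle\zeta,H_\omega\zeta\rangle-2\lambda\|\zeta\|^2+Q_f\geq0\qquad\qquad\forall\,\lambda\in\bbR.
\]
Hence $\|\zeta\|^4\leq Q_f\langle\zeta,H_\omega\zeta\rangle$, and $\langle\zeta,H_\omega\zeta\rangle=\frac12\omega([O_f,[H,O_f]])$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:B}}

The rest of the argument is the sum rule method of \cite{KLS88a}, applied to truncated correlations.
Assume $d\geq2$.
Consider the images $\omega'$ of $\omega$ under global spin rotations and lattice isometries.
They are pure periodic ground states with the same $|\mathbf m|$.
As $\omega$ is $2\bbZ^d$-invariant, they are parametrized by the product of $SU(2)$ with a finite group, and we write $\mathbb E$ for the Haar average.

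Let $\varepsilon\coloneqq-\mathbb E\,\omega'(\mathbf S_x\cdot\mathbf S_y)$ for neighboring $x,y$.
Comparing energy densities with the classical N\'eel state gives $\varepsilon\geq S^2$.
The function
\[
G(x-y)\coloneqq\mathbb E\big(\omega'(T_x^3T_y^3)-\omega'(T_x^3)\,\omega'(T_y^3)\big)
\]
is real, even, and positive definite, so $G(x)=\int e^{ik\cdot x}d\mu(k)$ for an even positive measure $\mu$.
Pure states cluster, so $G(x)\to0$ at infinity and $\mu$ has no atoms.

Let $E(k)\coloneqq\sum_i(1-\cos k_i)$ and $E'(k)\coloneqq\sum_i(1+\cos k_i)$.
For finitely supported $f$, set $w\coloneqq|2E\widehat f|^2$.
We may write $O_f=\sum_xg_xS_x^3$, where $(-1)^{|x|}g_x$ has Fourier transform $2E\widehat f$.
Then
\[
[O_f,[H,O_f]]=-\sum_{\langle xy\rangle}(g_x-g_y)^2(S_x^1S_y^1+S_x^2S_y^2),
\]
and Parseval's identity gives
\[
\mathbb E\,\omega'(O_f^2)=\int w\,d\mu,\qquad
Q_f=\int\frac{w}{4E}\,dk,\qquad
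\tfrac12\,\mathbb E\,\omega'([O_f,[H,O_f]])=\frac{2\varepsilon}3\int wE'\,dk .
\]
Taking square roots in Lemma \ref{lem:IR} and averaging, we get
\begin{equation}\label{eq:averaged}
\Big(\int w\,d\mu\Big)^2\leq\frac\varepsilon6\int\frac wE\,dk\int wE'\,dk .
\end{equation}
This extends to every continuous even $w\geq0$ vanishing near $0$, by approximating $\sqrt w/(2E)$ uniformly by real even trigonometric polynomials.
We apply it to functions with small support near a pair of points $\pm k$, and sum over a partition of unity.
Since $\mu$ is even and has no atom at $0$, the result is
\[
d\mu\leq\sqrt{\frac{\varepsilon E'}{6E}}\;dk .
\]

With $y=\frac1d\sum_i\cos k_i$, we have $E'/E=(1+y)/(1-y)$.
Evaluating $G$ on nearest neighbors now gives
\[
\frac{\varepsilon-|\mathbf m|^2}3=\int y\,d\mu\leq\sqrt{\frac\varepsilon6}\;I_d,
\qquad\text{that is,}\qquad
|\mathbf m|^2\geq\sqrt\varepsilon\big(\sqrt\varepsilon-\sqrt{3/2}\,I_d\big).
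\]
If $S>\sqrt{3/2}\,I_d$, the bound in Theorem \ref{thm:B} follows from $\sqrt\varepsilon\geq S$, and otherwise it is trivial.

The integrand of $I_d$ is convex in $y$, and a mean of $d+1$ cosines is the average of the $d+1$ means which omit one of them.
Hence $I_{d+1}\leq I_d$.
The values $I_2\approx0.65$ and $I_3\approx0.35$ \cite{KLS88b} give $\sqrt{3/2}\,I_2<1$ and $\sqrt{3/2}\,I_3<\frac12$.
This completes the proof of Theorem \ref{thm:B}.
\hfill\qed

\begin{rem}
For $S=\frac12$ and $d=2$, Theorem \ref{thm:A} and the decomposition into pure states hold, but our lower bound on $|\mathbf m|$ is vacuous.
We have not checked whether the sharper argument of \cite{CWN+26} transfers from the torus.
In no case do we prove that the pure periodic ground states form a single $SU(2)$ orbit.
\end{rem}

Our method uses a periodic family of parallel mirror planes, so it says nothing about regions with corners.

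\begin{question}
Do the periodic ground states of the models in Examples \ref{exs:models} satisfy Haag duality for quadrants, or for more general cones?
\end{question}

\end{document}
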